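# Kac's theorem for Grassmannian cluster categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jensen, King and Su categorified the cluster algebra of the Grassmannian by a category CM(B) of Cohen–Macaulay modules. Its Grothendieck group is the root lattice of a Kac–Moody root system $J_{k,n}$. We prove, for all $k,n$, that the classes of the indecomposable modules are exactly the roots of positive degree. A real root of degree $d$ is the class of exactly $d$ indecomposables, and an imaginary root is the class of infinitely many. We describe the modules of real root class and prove that every rigid one gives a cluster variable. The main tool is a deformation of graded modules to difference connections on $\mathbb P^1$.

## 1. Introduction

Fix $2\le k\le n-2$. Let $B=B_{k,n}$ be the completed path algebra of the doubled $n$-cycle, with arrows $x_i:i-1\to i$ and $y_i:i\to i-1$, modulo the relations $xy=yx$ and $x^k=y^{n-k}$. Put $t=xy$. The category $\mathrm{CM}(B)$ consists of the $B$-modules that are free of finite rank over $\mathbb C[[t]]$. Its reachable rigid indecomposables correspond bijectively to the cluster variables of $\mathbb C[\mathrm{Gr}(k,n)]$, frozen variables included [JKS].

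Regard the $y_i$ as inclusions. A module of rank $d$ is then a chain of $\mathbb C[[t]]$-lattices in $\mathbb C((t))^d$,
$$M_0\supseteq M_1\supseteq\dots\supseteq M_n=t^kM_0,\qquad tM_{i-1}\subseteq M_i.$$
Its *class* is $\alpha=(a_1,\dots,a_n)$, where $a_i=\dim M_{i-1}/M_i$. The torus weight of a cluster variable is the class of its module.

Classes lie in the lattice $\mathbb Z^n(k)$ of integer vectors whose *degree* $d=\frac1k\sum a_i$ is an integer. Equip this lattice with the form
$$(\alpha,\alpha)=\sum a_i^2+(2-k)d^2=2d^2-\sum a_i(d-a_i).$$
It is the root lattice of the star-shaped diagram $J_{k,n}$, with simple roots $\alpha_i=e_{i+1}-e_i$ for $1\le i<n$ and $\beta=e_1+\dots+e_k$. The node $\beta$ is attached to node $k$.

### Previous results

In finite type, Jensen, King and Su observed that the classes of indecomposables are the roots of positive degree, and that a root of degree $d$ occurs $d$ times [JKS, §2]. They had no explanation for the appearance of roots. Three problems arose.

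* Is the class of every indecomposable, or at least of every rigid indecomposable, a root? See [JKS, §8], [BBGL] and [BLS].
* Does a real root of degree $d$ occur $d$ times? For cluster variables this goes back to a conjecture of Zelevinsky; see [BBG, §2.2].
* Is the profile of a rigid indecomposable of real root class a cyclic permutation of a canonical profile? This is [BBGL, Conjecture 5.8].

Baur, Bogdanic and Garcia Elsener treated rank 2 in the two tame cases [BBG]. With Li, they proved that indecomposables give roots in rank 2, and in rank 3 when $k=3$; in the latter case they also proved the profile conjecture [BBGL]. For cluster variables of rank 2 see also [LY]. Computer enumerations in small rank appear in [CDH].

### New results

Let $\alpha$ have degree $d>0$, with $0\le a_i\le d$. For $w\in\mathbb Z$ write
$$w+a_1+\dots+a_i=p_id+r_i,\qquad 0\le r_i<d\quad(0\le i\le n).$$
An *$(\alpha,w)$-configuration* is a family of subspaces $U_i\subseteq\mathbb C^d$ of codimensions $r_i$, indexed by $i\in\mathbb Z/n$, such that
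$$U_i\subseteq U_{i-1}\ \text{ if }p_i=p_{i-1},\qquad U_{i-1}\subseteq U_i\ \text{ if }p_i=p_{i-1}+1 .$$
It defines a graded module by $M_i=t^{p_i}(U_i+t\,\mathbb C[[t]]^d)$.

For a graded module, let $\mu_{i,1}\le\dots\le\mu_{i,d}$ be the degrees of a homogeneous basis of $M_i$. Its *profile* [JKS, §6] is the sequence of $k$-subsets $I_1|\cdots|I_d$, where $I_r=\{i:\mu_{i,r}=\mu_{i-1,r}+1\}$.

Write the word $1^{a_1}\cdots n^{a_n}$ in a $d\times k$ array, filling the columns from left to right and each column from bottom to top. The rows form the *canonical profile* of $\alpha$ [BBGL].

**Theorem A.** *Let $\alpha\in\mathbb Z^n(k)$ have degree $d>0$.*

1. *There is an indecomposable of class $\alpha$ in $\mathrm{CM}(B)$ if and only if $\alpha$ is a root of $J_{k,n}$.*
2. *If $\alpha$ is a real root, there are exactly $d$ such modules up to isomorphism. For each $w=0,\dots,d-1$ there is a unique indecomposable $(\alpha,w)$-configuration up to $\mathrm{GL}_d$, and these give the $d$ modules $M(\alpha,w)$. Their profiles are the cyclic permutations of the canonical profile.*
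3. *If $\alpha$ is an imaginary root, there are infinitely many such modules.*

**Theorem B.** *For a real root $\alpha$ of positive degree, the following are equivalent:*

1. *$M(\alpha,w)$ is rigid;*
2. *some $(\alpha,w)$-configuration is preserved only by scalar matrices;*
3. *$M(\alpha,w)$ is reachable, so that its cluster character is a cluster variable.*

Thus **the weight of every Grassmannian cluster variable is a root, and a real root of degree $d$ is the weight of at most $d$ cluster variables.** Theorem B says exactly which ones occur. There can be fewer than $d$ (Example 6.4), so the multiplicity $d$ holds for indecomposable modules but not for cluster variables. We do not settle reachability for rigid modules of imaginary class.

The Kac polynomial $\mathrm{Kac}_\alpha(q)$ counts the absolutely indecomposable representations over $\mathbb F_q$, of dimension vector $\alpha$, of a quiver with diagram $J_{k,n}$.

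**Theorem C.** *Fix $\alpha$ of positive degree. If the characteristic of $\mathbb F_q$ is large enough, then $\mathrm{Kac}_\alpha(q)$ is the number of isomorphism classes of absolutely indecomposable graded modules of class $\alpha$ over $\mathbb F_q$ with $M_0$ generated in degree $0$.*

The lifting and counting arguments below are modelled on those of Crawley-Boevey [CB] and Crawley-Boevey–Van den Bergh [CBV] for quivers. We lift to difference connections, of the kind studied by Arinkin and Borodin [AB].

## 2. Reduction to graded modules

A *graded module* over a field $\Bbbk$ is a finite-dimensional space $V$ with finite increasing $\mathbb Z$-filtrations $F=(F_0,\dots,F_n)$ satisfying
$$F_{i-1}^{p-1}\subseteq F_i^p\subseteq F_{i-1}^p,\qquad F_n^p=F_0^{p-k}.$$
Morphisms are linear maps preserving all the filtrations. The associated chain of lattices is $M(F)_i=\prod_pF_i^pt^p$.

Put $w(F_i)=\sum_p p\dim F_i^p/F_i^{p-1}$ and $w(F)=w(F_0)$. The class $[F]$ has entries $a_i=w(F_i)-w(F_{i-1})$. Shifting the grading by one changes $w(F)$ by $d=\dim V$.

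Call $F$ *level* if $F_0$ jumps only at $0$. Call it *balanced* if, for each $i$, the jumps of $F_i$ lie in a set of two consecutive integers.

In this section $\Bbbk=\mathbb C$. The first lemma is standard; compare [JKS, Lemma 6.2].

**Lemma 2.1.** *$F$ is indecomposable if and only if $M(F)$ is. For indecomposable $F,F'$, we have $M(F)\cong M(F')$ if and only if $F$ is isomorphic to a shift of $F'$.*

*Proof.* A morphism $M(F)\to M(F')$ is a Laurent series $f=\sum f_jt^j$ with $f_jF_i^p\subseteq F_i'^{\,p+j}$. Suppose $\operatorname{End}F$ is local. If $g$ is inverse to $f$, then $\sum g_{-j}f_j=1$. Some term is invertible, so some $f_j$ is an isomorphism onto a shift of $F'$.

If $e=\sum e_jt^j$ is an idempotent endomorphism, then $e_0=\sum e_{-j}e_j$. The terms with $j\ne0$ are non-invertible, since $e_j$ is nilpotent for $j<0$. The unique eigenvalue of $e_0$ is therefore $0$ or $1$. Hence $\operatorname{rank}e=\operatorname{tr}e=\operatorname{tr}e_0\in\{0,d\}$. The converses are clear. ∎

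Fix $M_0$. The chains of class $\alpha$ starting at $M_0$ form a closed subvariety $Y$ of a product of Grassmannians of $M_0/t^kM_0$. Isomorphism classes are the orbits of $H=\operatorname{Aut}_{\mathbb C[[t]]}(M_0/t^kM_0)$.

A *grading* of $M_0$ is an action $\rho(s)t^rb_j=s^{r+\mu_j}t^rb_j$ of $\mathbb C^*$, for some basis $(b_j)$ and integers $\mu_j$. Its fixed points in $Y$ are graded modules.

**Proposition 2.2.** *If $M\in Y$ is indecomposable, there are $M'\in HM$ and a grading $\rho$ such that $N=\lim_{s\to0}\rho(s)M'$ is indecomposable.*

*Proof.* Choose $M'$ and $\rho$ with $\dim HN$ maximal. Suppose $N$ decomposes. By Lemma 2.1 there is a nontrivial graded decomposition $N=N'\oplus N''$. Let $\eta(s)\in H$ act by $1$ on $N'_0$ and by $s$ on $N''_0$. It commutes with $\rho$, and $\rho\eta^c$ is a grading for every integer $c$.

Choose complements to the subspaces $N_i/t^kM_0$ that are stable under $\rho$ and $\eta$. They give an affine chart $W$ of the product of Grassmannians, centred at $N$, on which both actions are linear. Write $W=\bigoplus W_{j,\varepsilon}$, where $j$ is the $\rho$-weight and $\varepsilon\in\{0,\pm1\}$ is the $\eta$-weight. Then
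$$M'=\sum_{j>0,\ \varepsilon}m_{j,\varepsilon}\in W.$$
Since $M'$ is indecomposable, it is not fixed by $\eta$. Let $j$ be least with $(m_{j,1},m_{j,-1})\neq0$. Among all $M'\in HM$ with $\rho$-limit $N$, choose one with $j$ maximal.

Suppose both $m_{j,\pm1}$ are tangent to $HN$ at $N$. Then $m_{j,\varepsilon}=\zeta_\varepsilon\cdot N$ for some $\zeta_\varepsilon\in\operatorname{Lie}H$ of weight $(j,\varepsilon)$, and $\zeta_\varepsilon^2=0$. For $h=(1-\zeta_1)(1-\zeta_{-1})$ we get
$$\rho(s)hM'=\rho(s)M'-s^j(m_{j,1}+m_{j,-1})+O(s^{j+1}).$$
This contradicts the maximality of $j$. So some $\xi=m_{j,\varepsilon}$ with $\varepsilon=\pm1$ is not tangent to $HN$.

The grading $\rho\eta^{-\varepsilon j}$ has weight zero on $\xi$ and positive weight on every other nonzero component of $M'$. The limit of $M'$ for this grading is therefore the point $\xi\in Y$. The orbit $H\xi$ contains the $\eta$-orbit $\mathbb C^*\xi$, so $N$ lies in its closure. But $N\notin H\xi$, since otherwise the line $\mathbb C\xi$ would lie in $HN$. Thus $\dim H\xi>\dim HN$, a contradiction. ∎

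**Lemma 2.3.** *If $N=\lim_{s\to0}\rho(s)M$ is balanced, then $M=N$.*

*Proof.* Suppose inductively that $M_{i-1}=N_{i-1}$. The graded space $N_{i-1}/tN_{i-1}$ has the form $W_p\oplus W_{p+1}$. Its subspace $S=M_i/tN_{i-1}$ has limit $\mathrm{pr}_p(S)\oplus(S\cap W_{p+1})$.

If $\mathrm{pr}_p(S)\neq0$ and $W_{p+1}\not\subseteq S$, then $N_i$ has basis elements of degrees $p$ and $p+2$, which is excluded. Otherwise $S$ is graded, so $M_i=N_i$. ∎

## 3. Lifting to difference connections

Let $\Bbbk$ be $\mathbb C$ or a finite field. Let $\mathcal O_\infty\subset\Bbbk(z)$ be the local ring at infinity. A vector bundle $E$ on $\mathbb P^1$ is a $\Bbbk(z)$-space with a $\Bbbk[z]$-lattice $E^\circ$ and an $\mathcal O_\infty$-lattice $E_\infty$. Its fibre $V=E_\infty/z^{-1}E_\infty$ is filtered by
$$F^p(E)=\text{image of }z^{-p}E^\circ\cap E_\infty .$$

Conversely, a filtration $\Phi$ of $V$ gives a bundle $E(\Phi)$ with
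$$E(\Phi)_\infty=V\otimes\mathcal O_\infty,\qquad E(\Phi)^\circ=\bigoplus_p\Phi^pz^p=z^DV[z].$$
Here $D$ is any grading splitting $\Phi$. The operators $D$ and $z^D$ act in degree $p$ by $p$ and $z^p$. By the Birkhoff–Grothendieck theorem, $E\cong E(F(E))$ by an isomorphism inducing the identity on $V$. Also $\deg E=-w(F(E))$.

Fix $\hbar\in\Bbbk$ and $\lambda\in\Bbbk^n$ with distinct entries.

**Definition.** A *connection* of class $\alpha$ is a bundle $E$ with an additive bijection $A$ of its generic fibre such that:

* $A(f(z)v)=f(z+\hbar)Av$ for all $f\in\Bbbk(z)$;
* $AE^\circ\subseteq E^\circ$, and $E^\circ/AE^\circ\cong\bigoplus_i\big(\Bbbk[z]/(z-\lambda_i)\big)^{a_i}$;
* $z^{-k}A$ preserves $E_\infty$ and induces the identity on $E_\infty/z^{-2}E_\infty$.

Note that $f(z+\hbar)\equiv f(z)\bmod z^{-2}$ for $f\in\mathcal O_\infty$. Morphisms of connections are bundle maps commuting with $A$.

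Define subsheaves $E_i\subseteq E$, equal to $E$ at infinity, by
$$E_i^\circ=AE^\circ+\prod_{j\le i}(z-\lambda_j)\,E^\circ .$$
Then $E_{i-1}/E_i$ is killed by $z-\lambda_i$ and has dimension $a_i$, and $E_n^\circ=AE^\circ$. It follows that
$$\operatorname{gr}(E,A)=(F(E_0),\dots,F(E_n))$$
is a graded module of class $\alpha$. This defines an additive functor.

**Theorem 3.1.** *Let $F$ be a graded module of class $\alpha$.*

1. *$F$ is isomorphic to $\operatorname{gr}(E,A)$ for some connection if and only if $\lambda\cdot[F']+\hbar w(F')=0$ for every direct summand $F'$ of $F\otimes\bar\Bbbk$.*
2. *Over $\mathbb C$, every connection of class $\alpha$ satisfies $\dim\operatorname{End}(E,A)\ge\frac12(\alpha,\alpha)$.*
3. *Suppose $\Bbbk=\mathbb F_q$, $F$ is level, and the condition in (1) holds. Then exactly $q^{-(\alpha,\alpha)/2}|\operatorname{End}F|$ connections on $V\otimes\mathcal O$ have associated graded module equal to $F$.*

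*Proof.* A *lift* of $F$ is a connection on $E=E(F_0)$ whose associated graded module equals $F$. We parametrize all lifts.

*Step 1: the chain $(E_i)$.* Split $F_{i-1}$ and $F_i$ simultaneously. This gives a grading $D'$ splitting $F_{i-1}$ and a homogeneous projector $\pi_i$ of rank $a_i$ such that $D'+\pi_i$ splits $F_i$.

The lattices between $E(F_{i-1})^\circ$ and its multiple by $z-\lambda_i$ are
$$z^{D'}\big(S+(z-\lambda_i)V[z]\big),\qquad S\subseteq V .$$
Taking leading coefficients shows that the filtration of such a lattice is $F_{i-1}^{p-1}+(S\cap F_{i-1}^p)$. This equals $F_i^p$ for all $p$ exactly when $S$ is the graph of a map
$$X^{(i)}:\ker\pi_i\to\operatorname{im}\pi_i$$
that strictly lowers the $D'$-degree.

Write $X^{(i)}=\sum_{j\ge1}X^{(i)}_j$, where $X_j^{(i)}$ lowers degree by $j$, and extend it by zero on $\operatorname{im}\pi_i$. The lattice is then $g_iE(F_i)^\circ$, where
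$$g_i=\Big(1+\sum_{j\ge1}X^{(i)}_jz^{-j}\Big)\big(1-\lambda_i\pi_iz^{-1}\big).$$
Each $g_i$ is the identity at infinity. So the chains $E=E_0\supseteq\dots\supseteq E_n$ with $E_{i-1}/E_i$ killed by $z-\lambda_i$ and $F(E_i)=F_i$ correspond bijectively to the tuples $(X^{(i)})$, through $E_i=g_1\cdots g_iE(F_i)$.

Let $c_i$ be the dimension of the space of maps $X^{(i)}$. Let $\nu_i=\sum_{r<s}|\mu_{i,r}-\mu_{i,s}|$, where the $\mu_{i,r}$ are the jumps of $F_i$. Passing from $F_{i-1}$ to $F_i$ raises $a_i$ jumps by one. There are $a_i(d-a_i)$ pairs consisting of a raised jump and an unraised one. Exactly $c_i$ of these pairs move closer, and the others move apart. Hence
$$\nu_i-\nu_{i-1}=a_i(d-a_i)-2c_i.$$
Since $\nu_n=\nu_0$,
$$\sum c_i=\tfrac12\sum a_i(d-a_i)=d^2-\tfrac12(\alpha,\alpha).\tag{3.1}$$

*Step 2: the operator $A$.* Let $G_1$ be the group of automorphisms of $E$ that are the identity on $V$. It is the affine space of all $h=1+\sum_{j\ge1}h_jz^{-j}$ with $h_jF_0^p\subseteq F_0^{p-j}$.

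Let $D$ split $F_0$, and let $\sigma$ be the substitution $z\mapsto z+\hbar$. Then $\sigma E^\circ=(1+\hbar/z)^DE^\circ$ and $E_n^\circ=z^kg_1\cdots g_nE^\circ$. The semilinear maps $A$ with $AE^\circ=E_n^\circ$ and leading term $z^k$ at infinity are therefore
$$A=z^k\,g_1\cdots g_n\,h\,(1+\hbar/z)^{-D}\sigma,\qquad h\in G_1 .$$
The remaining condition at infinity is the vanishing of the next coefficient:
$$h_1+\sum_iX^{(i)}_1=\sum_i\lambda_i\pi_i+\hbar D.\tag{3.2}$$
Thus the lifts are the solutions of one inhomogeneous linear equation in $\operatorname{End}V$.

*Step 3: solving the equation.* We claim that, under the trace form, the annihilator of all possible left sides of (3.2) is $\operatorname{End}F$.

A map $f$ annihilates all $h_1$ exactly when it preserves $F_0$, or equivalently $F_n$. Now suppose $f$ preserves $F_i$. Let $V^{p,\varepsilon}$ be the part of $V$ of $D'$-degree $p$ on which $\pi_i=\varepsilon$. The only components of $f$ that can violate $F_{i-1}$ are the maps $V^{p,1}\to V^{p+1,0}$. These are trace-dual to the components of $X_1^{(i)}$. Descending induction on $i$ proves the claim.

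So (3.2) is solvable exactly when
$$\operatorname{tr}\Big(f\cdot\big(\textstyle\sum\lambda_i\pi_i+\hbar D\big)\Big)=0\quad\text{for all }f\in\operatorname{End}F.$$
We may test this over $\bar\Bbbk$, where the endomorphism algebra is spanned by idempotents and nilpotents. Every endomorphism is block triangular for each of the chosen splittings. The trace therefore vanishes on nilpotents, and it equals $\lambda\cdot[F']+\hbar w(F')$ on a projection onto $F'$. This proves (1).

By (3.1), the space of lifts, when nonempty, is an affine space of dimension
$$\dim G_1+\dim\operatorname{End}F-\tfrac12(\alpha,\alpha).$$
For level $F$ we have $G_1=1$, which gives (3).

Finally, consider the automorphisms of $E$ whose value at infinity lies in $\operatorname{Aut}F$. They form a group of dimension $\dim G_1+\dim\operatorname{End}F$. It acts on the lifts, with stabilizers $\operatorname{Aut}(E,A)$. This gives (2). ∎

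## 4. The quiver $J_{k,n}$ and Theorem C

A module of class $d\beta$ has $M_i=t^{\min(i,k)}M_0$, so it is a sum of rank one modules. All three theorems are immediate in this case. From now on, $\alpha$ is not a multiple of $\beta$.

In this section $\hbar=0$. Call $\lambda$ *generic for $\alpha$* if:

* its entries are distinct, $\lambda\cdot\alpha=0$, and $c:=\lambda\cdot\beta\ne0$;
* $\lambda\cdot\gamma\neq0$ whenever $0\le\gamma\le\alpha$ and $\gamma\notin\mathbb Q\alpha$.

Here $\le$ compares coefficients of simple roots. Classes of modules are nonnegative in this order. A generic integer vector $\lambda$ exists, and it stays generic in all sufficiently large characteristics. Fix a generic $\lambda$.

A connection of class $\alpha$ on $V\otimes\mathcal O$ is a matrix polynomial
$$A(z)=z^k+O(z^{k-2})\quad\text{with}\quad\dim\ker A(\lambda_i)=a_i .$$
Indeed, $\deg\det A=kd=\sum a_i$, so the cokernel is automatically of the required form. The next lemma is an instance of the classical state-space realization of rational matrices.

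**Lemma 4.1.** *The groupoid of these matrix polynomials is equivalent to the groupoid of vector spaces $W$ with diagonalizable operators $\Lambda,\Lambda',P$ such that:*

* *$\Lambda$ has eigenvalues $\lambda_i$ with multiplicities $d-a_i$, for $i\le k$;*
* *$\Lambda'$ has eigenvalues $\lambda_j$ with multiplicities $a_j$, for $j>k$;*
* *$P$ is a projector of rank $d$, and $\Lambda-\Lambda'=cP$.*

*Proof.* Put $f(z)=\prod_{i\le k}(z-\lambda_i)$. Given $A$, write
$$A/f=1+\sum_{i\le k}R_i/(z-\lambda_i).$$
Then $\operatorname{rank}R_i=d-a_i$ and $\sum R_i=c$. Let $W=\bigoplus\operatorname{im}R_i$, and let $\Lambda$ act by $\lambda_i$ on the $i$th summand. Let $b=(R_i):V\to W$, and let $e:W\to V$ be the sum map. Then $eb=c$, so $P=be/c$ is a projector of rank $d$. Moreover,
$$A=f(z)\big(1+e(z-\Lambda)^{-1}b\big).\tag{4.1}$$
Put $\Lambda'=\Lambda-be$. For $j>k$,
$$\dim\ker A(\lambda_j)=\dim\ker\big(1+(\lambda_j-\Lambda)^{-1}be\big)=\dim\ker(\lambda_j-\Lambda').$$
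These dimensions add up to $\dim W$, so $\Lambda'$ is as required.

Conversely, given a triple, take $V=\operatorname{im}P$, let $b$ be the inclusion, put $e=cP$, and define $A$ by (4.1). Then $A=z^k+O(z^{k-2})$ and $\dim\ker A(\lambda_i)\ge a_i$ for all $i$. Since $\deg\det A=\sum a_i$, equality holds throughout. In particular, $e$ identifies the $\lambda_i$-eigenspace of $\Lambda$ with $\operatorname{im}R_i$. The two constructions are thus mutually inverse. ∎

Orient $J_{k,n}$ towards node $k$. A representation with injective arrows is a vector space with three flags. Every indecomposable representation of positive degree, other than the simple at $\beta$, is of this kind.

A triple as in Lemma 4.1 defines such a representation $X$. At node $i\le k$, take the sum of the $\Lambda$-eigenspaces for $\lambda_1,\dots,\lambda_i$. At node $i\ge k$, take the sum of the $\Lambda'$-eigenspaces for $\lambda_{i+1},\dots,\lambda_n$. At $\beta$, take $\operatorname{im}P$. The dimension vector of $X$ is $\alpha$.

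**Lemma 4.2** (compare [CB, Theorem 3.3]). *A triple of flags $X$ of dimension vector $\alpha$ arises in this way if and only if every summand of $X\otimes\bar\Bbbk$ has dimension vector orthogonal to $\lambda$. In that case, the triples inducing $X$ form an affine space of dimension $\dim\operatorname{End}X-\frac12(\alpha,\alpha)$.*

*Proof.* With the flags fixed, each operator ranges over a translate of the nilradical of its flag. The trace annihilator of the sum of the three nilradicals is $\operatorname{End}X$.

As in Step 3 above, the obstruction to solving $\Lambda-\Lambda'-cP=0$ vanishes on nilpotent endomorphisms. On a projection onto a summand with dimension vector $\gamma=(a_i')\in\mathbb Z^n(k)$ of degree $d'$, it equals
$$\sum_{i\le k}\lambda_i(d'-a_i')-\sum_{j>k}\lambda_ja_j'-cd'=-\lambda\cdot\gamma .$$
The dimensions of the three nilradicals add up to $(\dim W)^2-\frac12(\alpha,\alpha)$, which gives the last statement. ∎

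**Proof of Theorem C.** Write $\alpha=r\gamma$ with $\gamma$ primitive in the root lattice. Count the objects of Lemma 4.1 over $\mathbb F_q$, each with weight $1/|\mathrm{Aut}|$. Theorem 3.1 and Lemma 4.2 give
$$\sum_F\frac{|\operatorname{End}F|}{|\operatorname{Aut}F|}=\sum_X\frac{|\operatorname{End}X|}{|\operatorname{Aut}X|}.\tag{4.2}$$
The sums run over isomorphism classes of level graded modules and of triples of flags, respectively. In both, the class is $r\gamma$ and every summand over $\bar{\mathbb F}_q$ has class in $\mathbb N\gamma$. The same identity holds for smaller multiples of $\gamma$ and over every finite extension of $\mathbb F_q$.

In either category, consider $\bigoplus I^{m_I}$ with the $I$ pairwise non-isomorphic indecomposables, and write $\operatorname{End}I/\mathrm{rad}=\mathbb F_{q^{e_I}}$. This object contributes
$$\prod_I\prod_{j=1}^{m_I}(1-q^{-je_I})^{-1}.$$
By Galois descent, the indecomposables of class $s\gamma$ with $e_I=e$ correspond to Frobenius orbits of size $e$ of absolutely indecomposables of class $(s/e)\gamma$.

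Each side of (4.2) is therefore a sum of two terms. The first is $(1-q^{-1})^{-1}$ times the number of absolutely indecomposables of class $r\gamma$. The second is an expression, the same on both sides, in the corresponding numbers for smaller multiples of $\gamma$ over finite extensions. Induction on $r$ proves the theorem. ∎

By Kac's theorem [K1], the dimension vectors of indecomposable quiver representations over an algebraically closed field are the positive roots. For a positive root, $\mathrm{Kac}_\alpha(q)$ is a monic polynomial of degree $1-\frac12(\alpha,\alpha)$.

The existence of at least $m$ non-isomorphic indecomposable level graded modules of class $\alpha$ is a first-order statement about the field. If it holds over $\bar{\mathbb F}_p$ for all large $p$, it holds over $\mathbb C$. This gives the following.

**Corollary 4.3.** *Over $\mathbb C$, every root of positive degree is the class of an indecomposable level graded module. For an imaginary root there are infinitely many.*

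By Lemma 2.1, this proves Theorem A(3) and the existence assertion in A(1).

## 5. Completion of the proof of Theorem A

We work over $\mathbb C$. An $A$-stable subspace of the generic fibre of a connection defines a saturated subbundle and a quotient bundle. By the snake lemma, both are connections and their classes add up to the original class.

Call a connection *simple* if it has no proper nonzero stable subspace. A nonzero morphism between simple connections is generically invertible. If the two bundles have the same slope, it is an isomorphism. In particular, a simple connection has endomorphism algebra $\mathbb C$.

**Lemma 5.1.** *If $F$ is indecomposable of class $\alpha$, then $(\alpha,\alpha)\le2$.*

*Proof.* Write $(\alpha,w(F))=r(\gamma,m)$ with $(\gamma,m)$ primitive in $\mathbb Z^n(k)\oplus\mathbb Z$. Choose $(\lambda,\hbar)$ very general subject to $\lambda\cdot\gamma+\hbar m=0$. Then the $\lambda_i$ are distinct, and the only lattice vectors orthogonal to $(\lambda,\hbar)$ are the multiples of $(\gamma,m)$.

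By Theorem 3.1(1), $F$ lifts to a connection, which is necessarily indecomposable. By the same statement, each subquotient has invariants $(\text{class},w)$ in $\mathbb N(\gamma,m)$. So a composition series has at most $r$ factors, and they all have the same slope.

The endomorphism algebra is $\mathbb C\oplus\mathfrak n$, with $\mathfrak n$ a nilpotent ideal. Refine the filtration by the annihilators of the powers of $\mathfrak n$ to a composition series. Then $\mathfrak n$ strictly lowers this series. Hom spaces between its factors have dimension at most one, so $\dim\mathfrak n\le\binom r2$. Theorem 3.1(2) gives
$$\tfrac12r^2(\gamma,\gamma)\le1+\tbinom r2 .$$
The lattice is even. If $(\gamma,\gamma)>0$, this forces $r=1$ and $(\gamma,\gamma)=2$. ∎

For the rest of this section, $\hbar=0$ and $\lambda$ is generic for $\alpha$. Twisting by $\mathcal O(1)=\mathcal O(\infty)$ preserves connections and their classes.

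**Lemma 5.2.** *Let $(E,A)$ be simple. Then $E$ has a subsheaf of colength one that is a connection of the same class. There is also a connection of that class on a trivial bundle.*

*Proof.* The characteristic polynomial of $A$ over $\mathbb C(z)$ is irreducible, hence separable. So at a general point $z_0$, the operator $A(z_0)$ is invertible and diagonalizable. Any stable hyperplane in the fibre at $z_0$ defines a subsheaf $E'$ as required, and $E'$ is again simple.

For the second statement, twist so that $H^1(E(-1))=0$. If $E(-1)$ has a nonzero section, choose $z_0$ and the hyperplane so that the section does not lie in $E'(-1)$. Then $h^0$ drops by one and $H^1$ remains zero. Repeating, we reach $H^0(E(-1))=H^1(E(-1))=0$, which means that $E$ is trivial. ∎

**Proof of Theorem A(1).** Suppose there is an indecomposable of class $\alpha$. By Proposition 2.2 there is a graded one. Lift it to a connection and take a simple subconnection. Its class is proportional to $\alpha$, by Theorem 3.1(1).

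Lemmas 5.2, 4.1 and 4.2 now give a nonzero quiver representation all of whose summands have dimension vectors proportional to $\alpha$. By Kac's theorem, some positive root $\gamma$ is proportional to $\alpha$.

If $\gamma$ is real, Lemma 5.1 gives $\alpha=\gamma$. If $\gamma$ is imaginary, every nonzero rational multiple of $\gamma$ in the root lattice is a root [K2, Proposition 5.5]. In both cases $\alpha$ is a root. ∎

**Proof of Theorem A(2).** A real root $\alpha$ is primitive. By Theorem 3.1(1), every connection of class $\alpha$ is therefore simple, and its graded module is indecomposable.

Let $E,E'$ be connections of class $\alpha$ with $\deg E=\deg E'$. Theorem 3.1(2) gives $\dim\operatorname{End}(E\oplus E')\ge4$. So there is a nonzero morphism in one direction, and $E\cong E'$.

Corollary 4.3 and Theorem 3.1 give a connection $E^{(0)}$ of class $\alpha$ on the trivial bundle. Lemma 5.2 gives a chain
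$$E^{(0)}\supset E^{(1)}\supset\dots\supset E^{(d)},\qquad\deg E^{(w)}=-w.$$
By uniqueness, every connection of class $\alpha$ is a twist of one of these, and $E^{(d)}\cong E^{(0)}(-1)$.

Thus there are injections $\mathcal O(-1)^d\to E^{(w)}\to\mathcal O^d$. It follows that $E^{(w)}$ is a sum of copies of $\mathcal O$ and $\mathcal O(-1)$. So for every connection $E$ of class $\alpha$, the jumps of $F(E)$ lie in two consecutive integers.

Each $(E_i,A)$ is again a connection of class $\alpha$, because $E_i$ agrees near any finite point with either $E$ or $AE$. Hence $\operatorname{gr}(E,A)$ is balanced.

Every indecomposable graded module of class $\alpha$ lifts to a connection. So for each $w\in\mathbb Z$ there is exactly one such module $F$ with $w(F)=w$, and it is balanced. Balanced graded modules with these invariants are precisely the $(\alpha,w)$-configurations, through $U_i=F_i^{p_i}$. By Lemma 2.1 they give exactly $d$ indecomposables in $\mathrm{CM}(B)$, indexed by $w$ modulo $d$. By Proposition 2.2 and Lemma 2.3 there are no others.

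Finally, in a balanced graded module the ordered jumps are raised in cyclic order. The $s$th letter of $1^{a_1}\cdots n^{a_n}$ belongs to $I_r$ with $r\equiv1-w-s\pmod d$. For $w=0$ this is the canonical profile, and changing $w$ permutes the rows cyclically. ∎

## 6. Cluster variables

Rank one modules are reachable [JKS, OPS], so we assume $d\ge2$. We place $M(\alpha,w)$ in an abelian category where Schofield's induction applies, and transfer that induction to the cluster category.

### An abelian category

Let $J=\{i:p_i=p_{i-1}+1\}$, a $k$-subset of $\mathbb Z/n$. It is not a cyclic interval. Otherwise the $U_i$ would form two chains, which can be split simultaneously, and $M(\alpha,w)$ would decompose.

Let $Q$ be the acyclic quiver of type $\tilde A_{n-1}$ with arrows $x_i$ for $i\in J$ and $y_i$ for $i\notin J$. Let $R$ be its representation with all spaces $\mathbb C$ and all maps the identity. It is simple regular, and $\tau R=R$.

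Let $\mathcal A$ be the abelian category of triples $N=(U,V,\varphi)$, where $U\in\operatorname{rep}Q$, $V$ is a finite-dimensional space, and $\varphi:U\to R\otimes V$ is a morphism. Configurations are objects with $\varphi$ injective. Put $S=(0,\mathbb C,0)$ and $I=(R,\mathbb C,\mathrm{id})$. The object $I$ is injective. We identify $\operatorname{rep}Q$ with the objects having $V=0$.

For every $N'$ there is an exact sequence
$$0\to N'\to U'\oplus(I\otimes V')\to R\otimes V'\to0.$$
Also $\operatorname{Ext}^i_{\mathcal A}(N,U')=\operatorname{Ext}^i_Q(U,U')$. So $\mathcal A$ has global dimension at most two, and
$$\operatorname{Ext}^2_{\mathcal A}(N,N')=\operatorname{Ext}^1_Q(U,\operatorname{coker}\varphi').\tag{6.1}$$
Its Euler form is
$$\langle N,N'\rangle=\langle U,U'\rangle_Q-\langle U,R\rangle_Q\dim V'+\dim V\dim V'.$$

Every quotient of $R\otimes V'$ is a sum of preinjectives and copies of $R$. A copy of $R$ occurs in $\operatorname{coker}\varphi'$ only if $S$ is a summand of $N'$. Consequently,
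$$\operatorname{Ext}^2(N,N')=0\ \text{ if $U$ has no preinjective summand and $N'$ has no summand $S$.}\tag{6.2}$$
A preinjective summand of $U$ has no nonzero map to $R$, so it splits off from $N$.

Now let $N$ be the indecomposable $(\alpha,w)$-configuration, and put $u_i=\dim U_i$. Then $a_i=d\,[i\in J]+u_{i-1}-u_i$. Hence
$$\langle N,N\rangle=\tfrac12\sum_i(u_{i-1}-u_i)^2+d\sum_{i\in J}(u_{i-1}-u_i)+d^2=\tfrac12(\alpha,\alpha)=1 .$$
By (6.2),
$$\dim\operatorname{Ext}^1_{\mathcal A}(N,N)=\dim\operatorname{End}N-1.\tag{6.3}$$

Call an object *exceptional* if it is rigid and has endomorphism algebra $\mathbb C$.

**Lemma 6.1.** *Let $N\in\mathcal A$ be exceptional, not simple, and not a subobject of $I$. Then $N$ is a non-simple object of an exact abelian, extension-closed, hereditary subcategory of $\mathcal A$.*

*Proof.* If $V=0$, take $\operatorname{rep}Q$. Otherwise $\varphi\ne0$ and $U$ has no preinjective summand.

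We first show that $\operatorname{Hom}_Q(R,U)=0$. A nonzero map $f:R\to U$ is injective, since proper quotients of $R$ are preinjective. If $\varphi f\neq0$, then the injective object $I$ embeds in $N$, so $N=I$. If $\varphi f=0$, then composing $f$ with a nonzero component $U\to R$ of $\varphi$ gives a nonzero endomorphism of $N$ vanishing on $V$. Both cases are excluded.

The Auslander–Reiten formula now gives $\operatorname{Ext}^1_Q(U,R)=0$. By (6.1), $\operatorname{Ext}^2(N,-)=0$.

Write $\ell$ for length, and define a linear form on $K_0(\mathcal A)$ by
$$\theta_0(X)=\ell(N)\langle N,X\rangle-\ell(X).$$
It vanishes on $N$. It is negative on every proper nonzero subobject $X$, since $\operatorname{Hom}(N,X)=0$.

There is also a form $\theta_1$ that vanishes on $N$, is positive on the simples of $\operatorname{rep}Q$, and is positive on some subobject of $N$. If $\ker\varphi\neq0$, any form with the first two properties has the third. Otherwise $\dim V\ge2$, and indecomposability gives a vertex with $0\ne U_i\ne V$. The form
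$$X\longmapsto\dim U_i(X)-\frac{\dim U_i}{\dim V}\dim V(X)$$
vanishes on $N$ and is positive on the subobject $(U\cap(R\otimes U_i),\,U_i)$. A small perturbation of it gives $\theta_1$.

Let $\theta$ be the first point on the segment from $\theta_0$ to $\theta_1$ at which a proper nonzero subobject of $N$ has value zero. Then $N$ is $\theta$-semistable but not stable, in the sense of [Ki]. Let $\mathcal W$ be the extension closure of its stable factors. This is an exact abelian subcategory in which $N$ is not simple.

Both $\theta_0$ and $\theta_1$, and hence $\theta$, are positive on every nonzero quotient of $N$ lying in $\operatorname{rep}Q$. In particular $\theta(U)>0$, so $\theta(S)<0$. Thus $S$ is not a stable factor.

Nor is any stable factor a preinjective $Q$-representation $U''$. Indeed, $\operatorname{Ext}^1(X,U'')=\operatorname{Ext}^1_Q(U(X),U'')=0$ for every stable factor $X$ that is not of this kind. So the highest preinjective factor could be moved to the top of the filtration. It would then be a quotient of $N$ in $\operatorname{rep}Q$ with $\theta=0$.

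By (6.2), $\operatorname{Ext}^2_{\mathcal A}$ vanishes on $\mathcal W$. Hence $\mathcal W$ is hereditary. ∎

### Passage to the stable category

Let $\mathcal C$ be the stable category of $\mathrm{CM}(B)$. It is Hom-finite and 2-Calabi–Yau [JKS], and it is the singularity category of $B$ [Bu]. Every finitely generated $B$-module thus defines an object of $\mathcal C$, and short exact sequences give triangles.

Grade $B$ by giving the arrows of $Q$ degree $0$ and the other arrows degree $1$. We suppress completions when discussing graded modules. Let $L=R\otimes\mathbb C[t]$ be the rank one module on which an arrow of degree $j$ acts by $t^j$.

For $N\in\mathcal A$ put
$$(GN)_i=U_i\oplus tV[t].$$
Arrows of degree zero act through $U$ and by the identity on $tV[t]$. Arrows of degree one act by $t\varphi$ on $U_i$ and by $t$ on $tV[t]$. Since $J$ is not an interval, all defining relations of $B$ have positive degree. They hold on $GN$ because they hold on $L$.

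The functor $G$ is exact. It sends the indecomposable $(\alpha,w)$-configuration to $M(\alpha,w)$.

**Lemma 6.2.** *The degree $j$ part of $\operatorname{Ext}^1_B(GN,GN')$ is $\operatorname{Ext}^1_{\mathcal A}(N,N')$ for $j=0$, and is zero for $j>0$. If $N$ is rigid, then $GN$ is rigid in $\mathcal C$.*

*Proof.* Every graded $B[t^{-1}]$-module is a sum of copies of $L[t^{-1}]$. In particular, $L[t^{-1}]$ is an injective graded $B$-module.

The functor $G$ identifies $\mathcal A$ with the finitely generated graded modules $X$ such that $X_{<0}=0$ and $X\to X[t^{-1}]$ is bijective in positive degrees. This subcategory is closed under extensions, which proves the case $j=0$.

For $j>0$, truncate an extension of $GN$ by $GN'(j)$ to degrees $\ge0$. This gives
$$0\to L\otimes V'\to X_{\ge0}\to GN\to0 .$$
The inclusion $L\otimes V'\to L[t^{-1}]\otimes V'$ extends to $X_{\ge0}$. Its image lies in nonnegative degrees, and hence in $L\otimes V'$. So the truncated sequence splits, and therefore so does the original one.

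For the last statement, the map $\operatorname{Ext}^1_B(X,X')\to\operatorname{Hom}_{\mathcal C}(X,X'[1])$ is surjective, since the first syzygy of $X$ is Cohen–Macaulay. If $N$ is rigid, $\operatorname{Hom}_{\mathcal C}(GN,GN[1])$ therefore vanishes in degrees $\ge0$.

It remains to treat negative degrees. Graded $B$-modules are modules over $\mathbb C[x,y]/(f)$, with $f=x^k-y^{n-k}$, graded by $\mathbb Z^2/\mathbb Z(k,k-n)$. By graded Auslander–Reiten duality [AR], the Serre functor of their singularity category is the shift by $\deg f-\deg t$. For a hypersurface, the shift by $\deg f$ is $[2]$. Thus
$$\operatorname{Hom}_{\mathcal C}(X,X'[1])_j\cong\operatorname{Hom}_{\mathcal C}(X',X[1])_{-1-j}^{\,*}.$$
So the negative degrees vanish as well. ∎

### Reachability

The cluster-tilting objects consisting of rank one modules correspond to maximal weakly separated collections [JKS]. They all lie in one mutation class [OPS]. An object of $\mathcal C$ is *reachable* if it lies in $\operatorname{add}T$ for some $T$ in this class.

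Reachability is preserved by $[\pm1]$. To see this, note that the subsets in the rectangles cluster have at most two cyclic intervals. Their non-projective modules have two generators, and hence have syzygies of rank one. So the shift by $[-1]$ of this cluster again consists of rank one modules.

The next lemma is a form of the compatibility of Bongartz completions with mutation; see Cao [Ca].

**Lemma 6.3.** *Let $X\to Z\to Y\to X[1]$ be a triangle with $Z$ reachable. If $X$ is reachable and $Y\oplus Z$ is rigid, then $Y$ is reachable. Dually, if $Y$ is reachable and $X\oplus Z$ is rigid, then $X$ is reachable.*

*Proof.* We use the following standard facts [DK, IY, AIR]. All basic cluster-tilting objects have the same number $m$ of summands, and every rigid object can be completed to one. Two that share exactly $m-1$ summands differ by a mutation. The indices of the distinct indecomposable summands of a rigid object are linearly independent.

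Let $T=\bigoplus T_i$ be cluster-tilting. Form triangles $T_i\to Z_i\to Y_i\to T_i[1]$ from minimal left $\operatorname{add}Z$-approximations. Put $c(T)=Z\oplus\bigoplus Y_i$.

The object $c(T)$ is rigid. First, the approximation property gives $\operatorname{Hom}(Y_i,Z[1])=0$, and hence $\operatorname{Hom}(Z,Y_i[1])=0$. A map $Y_i\to Y_j[1]$ therefore factors through $T_i[1]$. Since $T$ is rigid, it then factors through $Z_j[1]$, so it is zero.

With respect to a cluster-tilting completion of $c(T)$, the index of $T_i[1]$ is $[Y_i]-[Z_i]$. By linear independence, $Z$ together with any $r$ of the $Y_i$ has at least $r$ distinct indecomposable summands. So $c(T)$ is cluster-tilting, up to multiplicities. Moreover, mutating $T$ changes $c(T)$ by at most one mutation.

Choose a reachable cluster-tilting $T'$ with $Z\in\operatorname{add}T'$. Then $T'[-1]$ is reachable, and $c(T'[-1])$ has the same summands as $T'$. Hence $c(T)$ is reachable for every reachable $T$.

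In the given triangle, $X\to Z$ is a left $\operatorname{add}Z$-approximation, because $\operatorname{Hom}(Y,Z[1])=0$. If $X\in\operatorname{add}T$, then $Y\in\operatorname{add}c(T)$. This proves the first statement, and the second is dual. ∎

**Proof of Theorem B.** We show by induction on length that $GN$ is reachable for every exceptional $N\in\mathcal A$.

If $N\subseteq I$, then $GN$ is a Cohen–Macaulay module of rank one. If $N$ is a simple $Q$-representation, then $GN$ is a simple $B$-module, whose syzygy has rank one. In both cases $GN$ is reachable.

Otherwise Lemma 6.1 applies. We use Schofield's induction theorem [Sc], in Ringel's form for hereditary length categories [Ri]. For a non-simple exceptional object $N$, it provides exceptional objects $X,Y$ with
$$\operatorname{Hom}(X,Y)=\operatorname{Hom}(Y,X)=\operatorname{Ext}^1(Y,X)=0$$
and an exact sequence $0\to Y^b\to N\to X^a\to0$ with $a,b>0$. The extension closure of $X,Y$ is equivalent to the category of representations of the Kronecker quiver with $e=\dim\operatorname{Ext}^1(X,Y)$ arrows. In that category $N$ is preprojective or preinjective. By induction, $GX$ and $GY$ are reachable.

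Suppose $N$ is the preprojective $P_r$, where $P_0=Y$. There are exact sequences
$$0\to P_0^e\to P_1\to X\to0,\qquad 0\to P_{j-1}\to P_j^e\to P_{j+1}\to0\quad(1\le j<r).$$
Each $P_j\oplus P_{j+1}$ is rigid, and so is its image in $\mathcal C$, by Lemma 6.2. Apply Lemma 6.3 first to the triangle $GX[-1]\to GP_0^e\to GP_1\to GX$, and then to the remaining sequences in turn. This shows that $GN$ is reachable. The preinjective case is dual.

Now let $N$ be the indecomposable $(\alpha,w)$-configuration. If $M(\alpha,w)$ is rigid, Lemma 6.2 and (6.3) give $\operatorname{End}N=\mathbb C$. So (1) implies (2).

A configuration as in (2) is indecomposable, so it is isomorphic to $N$ by Theorem A. By (6.3), $N$ is then exceptional, and $M(\alpha,w)=GN$ is reachable. So (2) implies (3). Reachable modules are rigid, so (3) implies (1). ∎

**Example 6.4.** In $J_{3,9}$, take the real root $\alpha=(2,1,1,2,1,1,2,1,1)$ of degree $4$. The proper subspaces in an $(\alpha,1)$-configuration are three lines and three hyperplanes in $\mathbb C^4$. There is always a rank one endomorphism that kills the three lines and has image in the intersection of the three hyperplanes. It preserves the configuration, so $M(\alpha,1)$ is not rigid. Thus $\alpha$ is the class of four indecomposables but the weight of at most three cluster variables.

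This is consistent with the enumeration in [CDH], which finds $288$ cluster variables of degree $4$ for $\mathrm{Gr}(3,9)$. By Theorem A there are $4\cdot84=336$ indecomposables of rank $4$.
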